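\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\def\C{{\mathbb C}}
\def\dbar{\bar\partial}
\def\w{\wedge}
\def\la{\langle}
\def\ra{\rangle}
\def\Re{{\rm Re}\,}
\def\Ker{{\rm Ker}\,}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\title[The $H^p$ corona theorem in domains of finite type]
{The $H^p$ corona theorem in domains of finite type in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32A35, 32T25, 32W10, 47A13}

\begin{document}

\begin{abstract}
We solve the $H^p$ corona problem, $1<p<\infty$, in every smoothly bounded
pseudoconvex domain of finite type in $\C^2$. For $p>2$ this was known
when the domain is strictly pseudoconvex, or convex. The data may be
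matrices, one linear solution operator serves for all $p$, and its norm
is bounded independently of the number of generators. We also prove a
division theorem of Wolff type for generically surjective matrices, and
we determine the Taylor spectrum of tuples of analytic Toeplitz
operators on $H^p$. The proof uses no holomorphic support functions. It
is based on duality, harmonic extension, and the maximal $L^q$ estimate
for $\dbar_b$.
\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be a bounded pseudoconvex domain with smooth boundary, and let
$F$ be an $r\times m$ matrix of holomorphic functions in $D$ such that
\begin{equation}\label{corona}
\epsilon^2 I\le FF^*\le I
\end{equation}
for some $\epsilon>0$. The $H^p$ corona problem asks whether
$F\psi=\phi$ has a solution $\psi$ in the Hardy space $H^p(D,\C^m)$ for
each $\phi\in H^p(D,\C^r)$. In the disc the answer is yes for all $p$ by
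Carleson's theorem. In several variables it is no for $p=\infty$. A smooth
counterexample in $\C^2$ was given in \cite{FS}, and Pan, Wang and Yu,
\cite{PWY}, have now found counterexamples in every bounded domain with
$C^2$ boundary of dimension at least two.

For $p\le2$ one can use $L^2$-methods. Andersson, \cite{A1}, \cite{A2},
solved the problem when $D$ has a plurisubharmonic defining function.
This assumption was weakened for $p=2$ by Chen and Xing, \cite{CX}, and
removed by Xing, \cite{Xi}. For $2<p<\infty$ pseudoconvexity is not
enough: \cite{Xi} contains a smooth counterexample in $\C^3$ with just
one point of infinite type. The positive results in this range are due to Amar,
\cite{Am}, in the ball, to Andersson and Carlsson, \cite{AC1},
\cite{AC2}, in strictly pseudoconvex domains (see \cite{A3} for
matrices), and to Alexandre, \cite{Al}, in convex domains of finite type.
They all use integral kernels built from holomorphic support functions.
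Such functions need not exist in a domain of finite type, even in $\C^2$,
\cite{KN}, and as far as we know the problem has been open for these
domains.

\smallskip

In this paper we settle the finite type case in two variables.
\emph{From now on $D$ is a bounded pseudoconvex domain in $\C^2$ with
$C^\infty$ boundary of finite type.}

\begin{thm}\label{main}
If $F$ satisfies \eqref{corona}, then there is a linear operator $T$
that maps $H^p(D,\C^r)$ into $H^p(D,\C^m)$ for every $1<p<\infty$, such
that $FT\phi=\phi$ and
$$
\|T\phi\|_{p}\le C\epsilon^{-r-4}\|\phi\|_{p}.
$$
The constant $C$ depends only on $D$, $p$ and $r$.
\end{thm}

Applying $T$ to constant vectors we get

\begin{cor}
A matrix that satisfies \eqref{corona} has a holomorphic right inverse
whose entries belong to $H^p(D)$ for all $p<\infty$.
\end{cor}

By \cite{PWY} there is no domain $D$ in which this extends to
$p=\infty$. Theorem~\ref{main} is the case $h\equiv\epsilon$ of the next
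result, where $F$ may fail to be surjective on a subvariety and may
degenerate at the boundary. In the disc, theorems of this kind go back to
Wolff.

\begin{thm}\label{wolff}
Let $F$ be a holomorphic $r\times m$ matrix and $h$ a holomorphic function
in $D$ such that $|h|^2I\le FF^*\le I$. Then there is a linear operator
$T$ that maps $H^p(D,\C^r)$ into $H^p(D,\C^m)$ for every $1<p<\infty$,
such that
$$
FT\phi=h^{r+4}\phi,\qquad \|T\phi\|_p\le C(D,p,r)\|\phi\|_p .
$$
\end{thm}

The method also applies at the other places of the Koszul complex.

\begin{thm}\label{taylor}
Let $F\colon D\to\C^m$ be bounded and holomorphic, and let $1<p<\infty$.
If $\inf|F|>0$, then the Koszul complex of $F$ over $H^p(D)$ is exact. In
general, the Taylor spectrum of the tuple of multiplications by the
components of $F$ on $H^p(D)$ is the closure of $F(D)$.
\end{thm}

We start from the pointwise minimal solution and correct it on the
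boundary. As in Wolff's proof, see \cite{Ga}, and in \cite{TW}, the
correction is obtained by duality. The main point is the treatment of the
test functions. By a theorem of Christ, a function $W$ on $\partial D$
with $\dbar_bW\in L^q$ is the sum of a CR function and a function with
both complex tangential derivatives in $L^q$. We extend $W$ to $D$ by the
ordinary Poisson integral. This extension commutes with multiplication by
bounded holomorphic functions on the first summand, and it almost does so
on the second. The error is small enough to control the $(0,2)$-form that
arises when there are more than two generators, so we never have to solve
a $\dbar$-equation in the interior.

\tableofcontents

\section{Complexes and associated forms}\label{complexes}

All functions and forms take values in finite-dimensional Hilbert spaces.
Consider bounded holomorphic morphisms
\begin{equation}\label{complex}
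E_3\stackrel{f_3}{\longrightarrow}E_2\stackrel{f_2}{\longrightarrow}E_1,
\qquad f_2f_3=0,
\end{equation}
between such spaces. They act on the coefficients of forms, and so they
commute with $\dbar$. We let $X$ and $Y$ denote constant
$(1,0)$-vectors. As derivatives they too act on the coefficients.

\begin{df}
Let $\phi$ and $G$ be holomorphic in $D$, with $|G|\le1$. A \emph{chain
dominated by $(\phi,G)$}, with constant $C_0$, is a triple of
$E_k$-valued $(0,k-1)$-forms $v_k$, $k=1,2,3$, in $D$ with the following
properties. The forms $v_1$ and $v_2$ are $C^1$, $v_3$ is measurable,
$v_1$ has a limit along almost every normal to $\partial D$,
\begin{equation}\label{chain}
\dbar v_1=f_2v_2,\qquad \dbar v_2=f_3v_3,
\end{equation}
and, for all $X$ and $Y$,
\begin{equation}\label{dom}
\begin{aligned}
|v_1|&\le C_0|\phi|,\\
|v_2(\bar X)|&\le C_0|\phi||XG|,\\
|Yv_2(\bar X)|&\le C_0\big(|Y\phi|+|\phi||YG|\big)|XG|,\\
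|v_3(\bar X,\bar Y)|&\le C_0|\phi||XG||YG|.
\end{aligned}
\end{equation}
\end{df}

Let $F$ and $h\not\equiv0$ be as in Theorem~\ref{wolff}. Put $E=\C^m$ and
let $\iota_j$ be interior multiplication on $\Lambda E$ by the $j$th row
of $F$. We use the beginning of the Buchsbaum--Rim complex, \cite{BR}:
\begin{gather*}
E_1=E,\qquad E_2=\Lambda^{r+1}E,\qquad E_3=(\Lambda^{r+2}E)^r,\\
f_2=\iota_r\cdots\iota_1,\qquad
f_3(\xi_1,\ldots,\xi_r)=\sum\iota_j\xi_j.
\end{gather*}
Since the $\iota_j$ anticommute, $Ff_2=0$ and $f_2f_3=0$. Moreover,
$\|f_2\|\le1$ and $\|f_3\|\le\sqrt r$. The forms in the next proof are,
apart from the power of $h$ and sign conventions, those of Andersson,
\cite[Section~3]{A3}.

\begin{prop}\label{forms}
Let $G=(F,h)/\sqrt{r+1}$, where $F$ is given the Hilbert--Schmidt norm.
For each $\phi\in H^p(D,\C^r)$ there is a chain dominated by $(\phi,G)$
such that $Fv_1=h^{r+4}\phi$. It depends linearly on $\phi$, and its
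constant depends only on $r$.
\end{prop}

\begin{proof}
We first work where $h\neq0$. Let $\sigma=F^*(FF^*)^{-1}$, with columns
$\sigma_j$, and let $\Sigma=\sigma_1\w\ldots\w\sigma_r$. Define
$v_1=h^{r+4}\sigma\phi$, $v_2(\bar X)=\Sigma\w\bar Xv_1$, and
$$
v_{3,j}(\bar X,\bar Y)=(-1)^{r-1}\Sigma\w
\big(\bar X\sigma_j\w\bar Yv_1-\bar Y\sigma_j\w\bar Xv_1\big).
$$
Since $F\sigma=I$, the vectors $\bar X\sigma_j$ and $\bar Xv_1$ lie in
$\Ker F$. Hence $f_2v_2=\dbar v_1$. Furthermore,
$$
\dbar v_2(\bar X,\bar Y)=\bar X\Sigma\w\bar Yv_1-\bar Y\Sigma\w\bar Xv_1,
\qquad
\bar X\Sigma=(-1)^{r-1}\sum_j\iota_j\Sigma\w\bar X\sigma_j,
$$
which gives $\dbar v_2=f_3v_3$.

Let $\Pi=I-\sigma F$ be the orthogonal projection onto $\Ker F$. We have
$(FF^*)^{-1}=\sigma^*\sigma$, and differentiation gives
\begin{align*}
\bar X\sigma&=\Pi(XF)^*\sigma^*\sigma, & Y\sigma&=-\sigma(YF)\sigma,\\
Y\Pi&=-\sigma(YF)\Pi, & Y(\sigma^*\sigma)&=-\sigma^*\sigma(YF)\sigma .
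\end{align*}
As $\|\sigma\|\le1/|h|$, it follows that
$$
\|\bar X\sigma\|\le\frac{|XF|}{|h|^2},\qquad
\|Y\sigma\|\le\frac{|YF|}{|h|^2},\qquad
\|Y\bar X\sigma\|\le\frac{2|XF||YF|}{|h|^3}.
$$
Together with $|h|\le1$ these estimates imply \eqref{dom}.

The same formulas and their adjoints show that $|v_k|\lesssim|h|^2$ and
$|\nabla v_k|\lesssim|h|$ locally in $D$, for $k=1,2$. If we set all
$v_k$ equal to zero where $h=0$, then $v_1$ and $v_2$ are therefore $C^1$,
and \eqref{chain} and \eqref{dom} hold everywhere. Finally, $v_1$ is a
continuous function of $(F,h,\phi)$, so it has normal limits almost
everywhere.
\end{proof}

\begin{ex}\label{koszul}
Assume that $r=1$ and $\epsilon\le|F|\le1$, and write $\iota=\iota_1$.
Let $\phi\in H^p(D,\Lambda^kE)$ satisfy $\iota\phi=0$. Take
$E_j=\Lambda^{k+j}E$, $f_2=f_3=\iota$, and
$$
v_1=\sigma\w\phi,\quad
v_2(\bar X)=\sigma\w\bar X\sigma\w\phi,\quad
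v_3(\bar X,\bar Y)=2\sigma\w\bar X\sigma\w\bar Y\sigma\w\phi .
$$
By the estimates of $\sigma$ above this is a chain dominated by
$(\phi,F)$, and $\iota v_1=\phi$.
\end{ex}

\section{Analysis at a boundary of finite type}\label{boundary}

Here we fix notation and state the known results that we need. Throughout,
$1<p<\infty$ and $1/p+1/q=1$. Constants in $\lesssim$ and $\sim$ may depend
on $D$ and $p$, but not on the dimensions of the target spaces. The quoted
estimates hold in this form, either by the same proofs as for scalar
functions or by the Marcinkiewicz--Zygmund averaging argument.

Let $\delta$ be the distance to $\partial D$, and let $\rho$ be a smooth
defining function that equals the signed distance near $\partial D$. Put
$$
L=2(\rho_{z_2}\partial_{z_1}-\rho_{z_1}\partial_{z_2}),\qquad
N=2(\rho_{\bar z_1}\partial_{z_1}+\rho_{\bar z_2}\partial_{z_2}).
$$
Near $\partial D$ these fields form an orthonormal frame with coefficients
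that are constant along the normals, $L\rho=0$, and $N\rho=1/2$. As a vector
in $\C^2$, $N(x)$ is the outer unit normal at $x\in\partial D$. We write
$x_t=x-tN(x)$ and $\pi(x_t)=x$, and we let
$U=\{x_t;\ 0<t<t_0\}$, where $t_0$ is small. In $U$ we have
$dV\sim dS(x)\,dt$. Let $D_s=\{z\in D;\ \delta>s\}$ and
$dz=dz_1\w dz_2$. There is a constant $c_0\ne0$ such that
\begin{equation}\label{restr}
\alpha\w dz=c_0\,\alpha(\bar L)\,dS\quad\text{on }\partial D_s,\quad
0\le s<t_0,
\end{equation}
for every $(0,1)$-form $\alpha$.

\smallskip

We need some classical potential theory, see \cite{St} and \cite{Da}. The
Poisson kernel and the Green function of $D$ satisfy
\begin{gather}
|\nabla_z^jP(z,y)|\lesssim\delta(z)^{1-j}|z-y|^{-4},\qquad j=0,1,2,
\label{poisson}\\
\mathcal G(z,\zeta)\lesssim
\min\big\{|z-\zeta|^{-2},\ \delta(z)\delta(\zeta)|z-\zeta|^{-4}\big\}.
\label{green}
\end{gather}
For a function $u$ in $D$, put
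$$
u^*(x)=\sup_{0<t<t_0}|u(x_t)|,\qquad
g(u)(x)^2=\int_0^{t_0}t|\nabla u(x_t)|^2dt .
$$
If $Pw$ is the Poisson integral of $w\in L^p(\partial D)$, then
\begin{equation}\label{LP}
\|(Pw)^*\|_p+\|g(Pw)\|_p\lesssim\|w\|_p .
\end{equation}
A function $\phi\in H^p$ is the Poisson integral of its boundary values,
and $\|\phi\|_p$ denotes their $L^p$ norm. Green's formula applied to
$|\phi|^p$, and locally to $|G|^2$, gives
\begin{gather}
\int_D\delta|\phi|^{p-2}|\nabla\phi|^2dV\lesssim\|\phi\|_p^p,\label{HS}\\
\int_{\{z\in U;\ |\pi z-x|<t,\ \delta(z)<t\}}\delta|\nabla G|^2dV\lesssim t^3
\label{isocarl}
\end{gather}
if $G$ is holomorphic and $|G|\le1$. Since $\partial D$ is connected, a
function $u\in L^p(\partial D)$ belongs to $H^p$ if and only if
$\int u\,\bar L\theta\,dS=0$ for all smooth $\theta$. This is the
Hartogs--Bochner theorem, see \cite{Ky}.

\smallskip

Next we recall the geometry of $\partial D$ from \cite{NSW}, \cite{NRSW}
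and \cite[Section~1]{Ca}. Let $\kappa$ be the maximal type and $\lambda$
the Levi form. Let $d$ be the control distance on $\partial D$ of the real
and imaginary parts $Z_1,Z_2$ of $L$, and let $B(x,R)$ be its balls. Define
$\Lambda$ and $\tau$ by
$$
\Lambda(x,R)=\sum_{j=2}^\kappa R^j\sum_{|\alpha|\le j-2}|Z^\alpha\lambda(x)|,
\qquad \Lambda(x,\tau(x,t))=t,
$$
and write $\tau(x_t)=\tau(x,t)$. Then $t^{1/2}\lesssim\tau(x,t)\lesssim
t^{1/\kappa}$ for $t\lesssim1$, and
\begin{equation}\label{scale}
A^{1/\kappa}\tau(x,t)\le\tau(x,At)\le A^{1/2}\tau(x,t),\qquad A\ge1 .
\end{equation}
For $R\lesssim1$,
\begin{equation}\label{volume}
|B(x,R)|\sim R^2\Lambda(x,R),\qquad
\Lambda(y,R)\sim\Lambda(x,R)\ \text{ if } d(x,y)\lesssim R .
\end{equation}
In particular the maximal operator $M$ of these balls is bounded on $L^p$.
For each $x\in\partial D$ there is a polynomial $p_x$, with bounded degree
and coefficients and with $p_x(0)=p_x'(0)=0$, such that the coordinates
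$$
\Phi_x(\zeta)=x+\zeta_1L(x)+\big(\zeta_2+p_x(\zeta_1)\big)N(x)
$$
satisfy, for $\zeta$ near $0$,
\begin{gather}
\rho(\Phi_x(\zeta))=\Re\zeta_2+O\big(\Lambda(x,|\zeta_1|)+|\zeta_2||\zeta|\big),
\label{normal}\\
d(x,\Phi_x(\zeta))\lesssim|\zeta_1|+\tau(x,|\zeta_2|)\quad
\text{if }\Phi_x(\zeta)\in\partial D.\label{ballbox}
\end{gather}
Since the maps $\Phi_x^{-1}$ are uniformly Lipschitz, \eqref{ballbox}
implies that
\begin{equation}\label{euclid}
d(x,y)\lesssim\tau(x,|x-y|),\qquad x,y\in\partial D.
\end{equation}

Let $\mathcal W^q$ be the space of functions $w$ on $\partial D$ for which
$$
\|w\|_{1,q}=\|w\|_q+\|Lw\|_q+\|\bar Lw\|_q<\infty .
$$
Smooth functions are dense in $\mathcal W^q$ by Friedrichs' lemma. Jerison's
Poincar\'e inequality, \cite{Je}, implies that, for smooth $w$,
\begin{equation}\label{hajlasz}
|w(x)-w(y)|\lesssim d(x,y)\big(H(x)+H(y)\big),\quad
H=M\big(|w|+|Lw|+|\bar Lw|\big),
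\end{equation}
see \cite[Section~3]{HK}.

Finally, $\bar L$ has closed range in $L^2(\partial D)$, \cite{Ko}. Let $S$
be the Szeg\H o projection and $K$ the relative fundamental solution of
$\bar L$. The following result is due to Christ, \cite{Ch1}, \cite{Ch2};
see also \cite{NRSW}.

\begin{thm}\label{christ}
If $W$ and $\bar LW$ are in $L^2(\partial D)$, then $K\bar LW=W-SW$. The
operator $K$ is bounded from $L^q(\partial D)$ to $\mathcal W^q$ for
$1<q<\infty$.
\end{thm}

\section{Tangential derivatives of bounded holomorphic functions}

Let $G$ be holomorphic with $|G|\le1$, and let $\phi\in H^p$. In $U$ we
define
\begin{equation}\label{ab}
b=\delta|\nabla G|+\tau|LG|,\qquad a=\delta|\nabla\phi|+|\phi|\,b .
\end{equation}

\begin{prop}\label{carl}
We have $b\lesssim1$, and the function
$$
\Theta(x)=\phi^*(x)+\int_0^{t_0}(ab)(x_t)\frac{dt}t
$$
satisfies $\|\Theta\|_p\lesssim\|\phi\|_p$.
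\end{prop}

The proof combines a standard way of estimating tangential derivatives,
cf.\ \cite{Gr}, with tent space arguments as in \cite{CMS}. We use the boxes
$$
Q^A(x,R)=\{z\in U;\ d(\pi z,x)<AR,\ R/A<\tau(z)<AR\}.
$$
By \eqref{volume}, $\delta\sim\Lambda(x,R)$ in $Q^A(x,R)$, and the volume
of the box is $\lesssim R^2\Lambda(x,R)^2$.

\begin{lma}\label{mean}
For each $A\ge2$ there is $A'>A$ such that
$$
\sup_{Q^A(x,R)}\big(|u|+R|Lu|\big)\lesssim
\frac1{R^2\Lambda(x,R)^2}\int_{Q^{A'}(x,R)}|u|\,dV
$$
for all holomorphic $u$ and all small $R$.
\end{lma}

\begin{proof}
Let $z=y_t\in Q^A(x,R)$, and let $\Delta$ be the polydisc
$|\zeta_1|<c\tau(z)$, $|\zeta_2+t|<ct$. If $c$ and $R$ are small, then
\eqref{normal} shows that $\Phi_y(\Delta)\subset D$ and that
$t/2<\delta<2t$ there. For $z'\in\Phi_y(\Delta)$ the point $\pi z'$ thus
has coordinates $|\zeta_1|\lesssim\tau(z)$, $|\zeta_2|\lesssim t$, and
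\eqref{ballbox} gives $d(\pi z',y)\lesssim\tau(z)$. By \eqref{volume} and
\eqref{scale}, $\tau(z')\sim\tau(z)$. Hence
$\Phi_y(\Delta)\subset Q^{A'}(x,R)$ for a suitable $A'$. The Jacobian of
$\Phi_y$ has modulus one, $\Phi_y(0,-t)=z$, and
$\partial_{\zeta_1}\Phi_y(0,-t)=L(z)$. The lemma now follows from Cauchy's
estimates in $\Delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{carl}]
The bound $b\lesssim1$ follows from Cauchy's estimates and
Lemma~\ref{mean}. Let $R_k=2^{-k}R_0$, $k\ge0$, with $R_0$ small. The part
of $U$ where $\tau>R_0$ is relatively compact in $D$ and contributes
$O(\|\phi\|_p)$ to $\Theta$, so we disregard it. Put
$$
Q_k(x)=\{z;\ d(\pi z,x)<R_k,\ R_{k+1}<\tau(z)\le R_k\},\quad
Q_k^*(x)=Q^{A}(x,R_k),
$$
where $A$ is the number that Lemma~\ref{mean} associates with $2$. Let
$$
\alpha_k(x)^2=\frac1{|B(x,R_k)|}\int_{Q_k^*(x)}\delta|\nabla\phi|^2dV,
\qquad \varphi_k(x)=\sup_{Q_k^*(x)}|\phi|,
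$$
and define $\beta_k$ like $\alpha_k$, with $G$ in place of $\phi$. Notice
that $\beta_k\lesssim1$. Lemma~\ref{mean}, applied to the gradients, gives
\begin{equation}\label{sups}
\delta|\nabla\phi|\lesssim\alpha_k(x),\qquad
\delta|\nabla G|+\delta R_k|L\nabla G|\lesssim\beta_k(x)
\quad\text{in }Q_k(x).
\end{equation}
Applied to $\phi$ it gives $\varphi_k(x)\lesssim M\phi^*(y)$ whenever
$d(x,y)<R_k$.

\smallskip

We first estimate $b$. Let $y_t\in Q_k(x)$ and follow the normal $y_s$,
$s\ge t$, until $\tau=R_0$, where $|LG|\lesssim1$. For $j\le k$, the piece
on which $R_{j+1}<\tau\le R_j$ lies in $Q_j(x)$, and the integral of $ds/s$
over it is at most $\kappa\log2$. Since the coefficients of $L$ are
constant along the normal, \eqref{sups} shows that
$|\partial_sLG(y_s)|\lesssim\beta_j(x)/(R_js)$ on this piece. Therefore
\begin{equation}\label{gamma}
b\lesssim\gamma_k(x):=2^{-k}+\sum_{j\le k}2^{j-k}\beta_j(x)
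\quad\text{in }Q_k(x).
\end{equation}
We claim that
\begin{equation}\label{packing}
\int_{B(x,2R_i)}\sum_{k\ge i}\gamma_k^2\,dS\lesssim|B(x,R_i)| .
\end{equation}
By the Cauchy--Schwarz inequality and the bound $\beta_j\lesssim1$ we have
$\sum_{k\ge i}\gamma_k^2\lesssim1+\sum_{j\ge i}\beta_j^2$. By Fubini's
theorem, the integral of the last sum over $B(x,2R_i)$ is dominated by the
integral of $\delta|\nabla G|^2$ over a set
$$
\{z\in U;\ \pi z\in B(x,CR_i),\ \delta(z)<t\},\qquad t=C\Lambda(x,R_i).
$$
Cover $B(x,CR_i)$ with bounded overlap by Euclidean balls in $\partial D$
of radius $t$ centered in it. By \eqref{euclid} they lie in $B(x,C'R_i)$, so
their number is $\lesssim|B(x,R_i)|/t^3$. Now \eqref{packing} follows from
\eqref{isocarl}.

The estimate \eqref{packing} yields a Carleson embedding. If
$0\le\omega_k(x)\le\omega(y)$ whenever $d(x,y)<R_k$, then
\begin{equation}\label{embed}
\sum_k\int\omega_k\gamma_k^2\,dS\lesssim\int\omega\,dS .
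\end{equation}
In fact, the balls $B(x,R_k)$ with $\omega_k(x)>\mu$ lie in
$\{\omega>\mu\}$. Choose a maximal disjoint family $B(x_l,R_{k_l})$ among
them, taking larger radii first. Each pair $(x,k)$ with $\omega_k(x)>\mu$
then satisfies $k\ge k_l$ and $x\in B(x_l,2R_{k_l})$ for some $l$. Apply
\eqref{packing} to these balls and integrate in $\mu$.

\smallskip

Now let $u\ge0$ with $\|u\|_q=1$, and let $u_k(x)$ be the mean of $u$ over
$B(x,R_k)$. Then $u_k(x)\lesssim Mu(y)$ if $d(x,y)\lesssim R_k$. The piece
of the normal at $x$ on which $R_{k+1}<\tau\le R_k$ lies in $Q_k(y)$ for
every $y\in B(x,R_k)$. Averaging over such $y$ and using \eqref{sups} and
\eqref{gamma}, we get
$$
\int u(x)\int(ab)(x_t)\frac{dt}t\,dS(x)\lesssim
\sum_k\int u_k\varphi_k\gamma_k^2\,dS+\sum_k\int u_k\alpha_k\gamma_k\,dS .
$$
By \eqref{embed} and \eqref{LP}, the first sum is
$\lesssim\int Mu\,M\phi^*dS\lesssim\|\phi\|_p$.

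If $p\ge2$, the square of the second sum is at most
$$
\Big(\sum_k\int\alpha_k^2u_k^{2-q}dS\Big)\Big(\sum_k\int u_k^q\gamma_k^2dS\Big)
\lesssim\int g(\phi)^2(Mu)^{2-q}dS\int(Mu)^qdS ,
$$
by Fubini's theorem and \eqref{embed}. This is $\lesssim\|\phi\|_p^2$ by
H\"older's inequality and \eqref{LP}. If $p<2$, we bound the square instead by
$$
\Big(\sum_k\int\alpha_k^2\varphi_k^{p-2}dS\Big)
\Big(\sum_k\int u_k^2\varphi_k^{2-p}\gamma_k^2dS\Big).
$$
The first factor is $\lesssim\|\phi\|_p^p$ by \eqref{HS}. The second is
$\lesssim\int(Mu)^2(M\phi^*)^{2-p}dS\lesssim\|\phi\|_p^{2-p}$ by
\eqref{embed}. Taking the supremum over $u$ completes the proof.
\end{proof}

\section{Harmonic extension of test functions}

The Poisson integral of a function in $\mathcal W^q$ varies by about $\tau$
over distances of size $\delta$. This matches the factor $\tau$ in
\eqref{ab}.

\begin{prop}\label{ext}
Let $w\in C^\infty(\partial D)$ and $\tilde w=Pw$. There are nonnegative
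functions $\Gamma$ on $\partial D$ and $\eta_1,\eta_2$ in $U$ such that
$\|\Gamma\|_q\lesssim\|w\|_{1,q}$ and, for $x_t\in U$,
\begin{gather}
\int P(x_t,y)|w(y)-w(x)|\,dS(y)+t|\nabla\tilde w(x_t)|\le\tau(x,t)\Gamma(x),
\label{e1}\\
|\bar L\tilde w(x_t)|\le\Gamma(x),\label{e2}\\
|\nabla\bar L\tilde w|+|\nabla\tilde w|\le\eta_1+\eta_2,\label{e3}\\
\Big(\int_0^{t_0}t\,\eta_1(x_t)^2dt\Big)^{1/2}+\int_0^{t_0}\eta_2(x_t)\,dt
\le\Gamma(x).\label{e4}
\end{gather}
\end{prop}

\begin{proof}
Let $H$ be as in \eqref{hajlasz}, and let $\Gamma_0$ be the sum of $H$ and
its Euclidean Hardy--Littlewood maximal function on $\partial D$. Then
$\|\Gamma_0\|_q\lesssim\|w\|_{1,q}$. If $|x-y|\le2^jt$, $j\ge0$, then
$d(x,y)\lesssim2^{j/2}\tau(x,t)$ by \eqref{euclid} and \eqref{scale}.
Splitting $\partial D$ into dyadic annuli, we get from \eqref{hajlasz} that
$$
\int\frac{t\,|w(y)-w(x)|}{(t+|x-y|)^4}\,dS(y)\lesssim
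\sum_{j\ge0}2^{-j}2^{j/2}\tau(x,t)\Gamma_0(x)\lesssim\tau(x,t)\Gamma_0(x).
$$
By \eqref{poisson} this bounds the integral in \eqref{e1}. Subtracting the
constant $w(x)$ from $w$, we also find that
\begin{equation}\label{grad}
t|\nabla\tilde w(z)|+t^2|\nabla^2\tilde w(z)|\lesssim\tau(x,t)\Gamma_0(x),
\qquad |z-x_t|\le t/2 .
\end{equation}

Consider $e=\bar L\tilde w-P(\bar Lw)$. It is smooth in $\overline D$ and
vanishes on $\partial D$, because $\bar L$ is tangential. Since $\tilde w$
is harmonic, $|\Delta e|\lesssim|\nabla\tilde w|+|\nabla^2\tilde w|$. Hence
$$
|\Delta e(z)|\lesssim t^{1/\kappa-2}\Gamma_0(x),\qquad|z-x_t|\le t/2,
$$
and $|\Delta e|\lesssim\|w\|_q$ in $D\setminus U$. By \eqref{green}, the
integral of $\mathcal G(x_t,y_s)$ over $\partial D$, with respect to either
$x$ or $y$, is $\lesssim\min(s,t)$, and
$\int_D\mathcal G(x_t,\zeta)dV(\zeta)\lesssim t$. Write $e_t(x)=e(x_t)$.
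Green's representation of $e$ and Schur's test give, for $t<2t_0$,
$$
\|e_t\|_q\lesssim
\Big(t+\int_0^{t_0}\min(s,t)\,s^{1/\kappa-2}ds\Big)\|w\|_{1,q}
\lesssim t^{1/\kappa}\|w\|_{1,q}.
$$
By interior estimates, $t|\nabla e(x_t)|$ is dominated by the mean of $|e|$
over the ball $|z-x_t|<t/2$ plus $t^2$ times the supremum of $|\Delta e|$
there. Therefore $\|(\nabla e)_t\|_q\lesssim t^{1/\kappa-1}\|w\|_{1,q}$, and so
$$
\Gamma_1(x)=\int_0^{t_0}|\nabla e(x_t)|\,dt
$$
satisfies $\|\Gamma_1\|_q\lesssim\|w\|_{1,q}$. Moreover,
$|e(x_t)|\le\Gamma_1(x)$.

Take $\eta_1=|\nabla P(\bar Lw)|$ and $\eta_2=|\nabla e|+|\nabla\tilde w|$,
and let $\Gamma$ be a large multiple of
$$
\Gamma_0+\Gamma_1+(P\bar Lw)^*+g(P\bar Lw).
$$
The proposition follows from \eqref{grad}, \eqref{LP}, and the bound
$\int_0^{t_0}\tau\,dt/t\lesssim1$.
\end{proof}

\section{Correction on the boundary}

We now return to the complex \eqref{complex} and prove the result on which
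all the theorems in the introduction rest.

\begin{thm}\label{correct}
Let $\phi\in H^p$, and let $(v_1,v_2,v_3)$ be a chain dominated by
$(\phi,G)$ with constant $C_0$. Then there is $u\in L^p(\partial D,E_2)$
such that $\psi=v_1-f_2u$ on $\partial D$ is the boundary value of a
function in $H^p(D,E_1)$, and
$$
\|\psi\|_p\le CC_0\|\phi\|_p .
$$
Here $C$ depends only on $D$, $p$ and a bound for the norms of $f_2$ and
$f_3$. The function $u$ depends linearly on the chain and does not depend
on $p$.
\end{thm}

We may assume that $C_0=1$. Let $\la\ ,\ \ra$ be the bilinear pairing of
$E_k$ with its dual $E_k^*$, combined with the wedge product of forms, and
let $f_k^t$ be the transpose of $f_k$. For $w\in L^1(\partial D,E_2^*)$ we
introduce the commutator
$$
\mathcal Cw=f_3^tPw-P(f_3^tw)
$$
and, for small $s>0$, the functional
$$
J_s(w)=\int_{D_s}\big(\la v_3,\mathcal Cw\ra-\la v_2,\dbar Pw\ra\big)\w dz .
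$$
If $w\in H^2$, then $\mathcal Cw=0$ and $\dbar Pw=0$. Thus
\begin{equation}\label{kill}
J_s(w)=0,\qquad w\in H^2(D,E_2^*).
\end{equation}

\begin{lma}\label{key}
For $w\in\mathcal W^q$ the limit $J(w)=\lim_{s\to0}J_s(w)$ exists, and
$$
|J(w)|\lesssim\|\phi\|_p\|w\|_{1,q}.
$$
\end{lma}

\begin{proof}
Each $J_s$ is continuous on $L^1$. By density it is therefore enough to
prove, for smooth $w$, that the limit exists and that the estimate holds
for $J_s$ uniformly in $s$. Integrals over fixed compact subsets of $D$
are $O(\|\phi\|_p\|w\|_q)$, so we only have to consider $U$. We use the
functions $a,b,\Theta$ from Proposition~\ref{carl} and
$\tilde w,\Gamma,\eta_1,\eta_2$ from Proposition~\ref{ext}. Notice that
$\int\Theta\Gamma\,dS\lesssim\|\phi\|_p\|w\|_{1,q}$.

Since $\mathcal C$ annihilates constants, we can replace $w$ by $w-w(x)$
in $\mathcal Cw(x_t)$, and \eqref{e1} gives
$|\mathcal Cw(x_t)|\lesssim\tau\Gamma(x)$. By \eqref{dom}, at the point $x_t$,
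$$
|v_3||\mathcal Cw|\lesssim|\phi||NG||LG|\,\tau\Gamma\lesssim\frac{ab}t\,\Gamma .
$$
Hence the first term in $J_s$ is absolutely integrable, with integral
$\lesssim\int\Theta\Gamma\,dS$.

For the second term we use Wolff's integration by parts. Write
$\la v_2,\dbar\tilde w\ra\w dz=A\,dV$. Let $\chi$ be a smooth function in
$\overline D$ that equals $1$ near $\partial D$ and vanishes in
$D\setminus U$, and let $V=2\chi N$. Then $V\rho=\chi$, and $\rho+s=0$ on
$\partial D_s$, so
$$
\int_{D_s}\chi A\,dV=-\int_{D_s}(\rho+s)\big(VA+A\,{\rm div}\,V\big)\,dV .
$$
Here $|\rho+s|\le\delta$ on the support of $V$. By dominated convergence
the lemma follows once we show that
\begin{equation}\label{goal}
\int_0^{t_0}t\big(|NA|+|A|\big)(x_t)\,dt\lesssim\Theta(x)\Gamma(x).
\end{equation}

Letting $N$ act on the coefficients of the forms, we have
$$
NA\,dV=\la Nv_2,\dbar\tilde w\ra\w dz+\la v_2,N\dbar\tilde w\ra\w dz .
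$$
Evaluate the first term in the frame $\bar L,\bar N$. By \eqref{dom},
\eqref{e1} and \eqref{e2}, its contribution to $t|NA|$ is dominated by
$$
t\big(|N\phi|+|\phi||NG|\big)
\big(|LG||\bar N\tilde w|+|NG||\bar L\tilde w|\big)
\lesssim a\Big(\frac b\tau\cdot\frac{\tau\Gamma}t+\frac bt\,\Gamma\Big)
=\frac{2ab}t\,\Gamma .
$$
For the second term, let
$\mathcal H(X,\bar Y)=\sum X_j\bar Y_k\,\partial_{z_j}\partial_{\bar z_k}\tilde w$.
The components of $N\dbar\tilde w$ are $\mathcal H(N,\bar L)$ and
$\mathcal H(N,\bar N)$. Since $\tilde w$ is harmonic and the frame is
orthonormal, $\mathcal H(N,\bar N)=-\mathcal H(L,\bar L)$. Moreover,
$\mathcal H(X,\bar L)=X\bar L\tilde w+O(|\nabla\tilde w|)$ for unit vectors
$X$. Thus \eqref{e3} gives $|N\dbar\tilde w|\lesssim\eta_1+\eta_2$. Since
also $|\dbar\tilde w|\lesssim\eta_1+\eta_2$ and
$t|v_2|\lesssim|\phi|b$, we conclude that
$$
t\big(|NA|+|A|\big)\lesssim\frac{ab}t\,\Gamma+|\phi|\,b\,(\eta_1+\eta_2).
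$$
The integral in $t$ of the first term is at most $\Theta\Gamma$. By
\eqref{e4} and the bound $b\lesssim1$, the integral of the second one is
$$
\lesssim\Big(\int_0^{t_0}|\phi|^2b^2\frac{dt}t\Big)^{1/2}\Gamma+\phi^*\Gamma
\le\Big(\phi^*\int_0^{t_0}ab\,\frac{dt}t\Big)^{1/2}\Gamma+\phi^*\Gamma
\le2\Theta\Gamma .
$$
This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{correct}]
By Lemma~\ref{key} and Theorem~\ref{christ} there is a unique
$u\in L^p(\partial D,E_2)$ such that
\begin{equation}\label{udef}
-c_0\int_{\partial D}\la u,\xi\ra\,dS=J(K\xi),\qquad
\xi\in L^q(\partial D,E_2^*),
\end{equation}
and $\|u\|_p\lesssim\|\phi\|_p$. It is determined by the smooth $\xi$, so
it does not depend on $p$, and it is linear in the chain. It remains to
show that $v_1-f_2u$ is a CR function.

Let $\theta\in C^\infty(\overline D,E_1^*)$, and let $W=f_2^t\theta$ on
$\partial D$. Then $W$ and $\bar LW=f_2^t\bar L\theta$ are bounded. Since
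$f_3^tW=0$, we have $\mathcal CW=f_3^tPW$. By \eqref{chain} and Stokes'
theorem,
$$
J_s(W)=\int_{\partial D_s}\la v_2,PW\ra\w dz .
$$
Because $f_2$ is the Poisson integral of its boundary values,
$$
|f_2^t\theta-PW|(z)\lesssim\int P(z,y)|\theta(z)-\theta(y)|\,dS(y)
\lesssim s\log(1/s),\qquad z\in\partial D_s,
$$
with a constant that depends on $\theta$. On the other hand,
$|v_2(\bar L)|\lesssim\phi^*/\tau\lesssim\phi^*s^{-1/2}$ on $\partial D_s$.
In view of \eqref{restr} we can thus replace $PW$ by $f_2^t\theta$ with an
error that tends to zero with $s$. By \eqref{chain} and Stokes' theorem on
$\partial D_s$,
$$
J_s(W)=\int_{\partial D_s}\la\dbar v_1,\theta\ra\w dz+o(1)
=-c_0\int_{\partial D_s}\la v_1,\bar L\theta\ra\,dS+o(1).
$$
However, \eqref{kill} and Theorem~\ref{christ} show that
$J_s(W)=J_s(W-SW)=J_s(K\bar LW)$. Let $s\to0$, using that $v_1$ has normal
limits and is dominated by $\phi^*$. By \eqref{udef} we obtain
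$$
\int_{\partial D}\la v_1,\bar L\theta\ra\,dS
=\int_{\partial D}\la u,f_2^t\bar L\theta\ra\,dS .
$$
This holds for all $\theta$, so $\psi=v_1-f_2u$ belongs to $H^p$. Clearly
$\|\psi\|_p\lesssim\|\phi\|_p$.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{main} and \ref{wolff}]
If $h\equiv0$, take $T=0$. Otherwise apply Theorem~\ref{correct} to the
chain in Proposition~\ref{forms}, and let $T\phi=\psi$. This operator is
linear and independent of $p$, and its norm has the stated bound. Since
$Ff_2=0$, we have $F\psi=Fv_1=h^{r+4}\phi$ on $\partial D$. Both $F\psi$
and $h^{r+4}\phi$ are in $H^p$, so they agree in $D$. This proves
Theorem~\ref{wolff}. For Theorem~\ref{main}, take $h\equiv\epsilon$ and
divide $T$ by $\epsilon^{r+4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{taylor}]
Assume that $\inf|F|>0$. After scaling, $|F|\le1$. If
$\phi\in H^p(D,\Lambda^k\C^m)$ and $\iota\phi=0$, then
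Theorem~\ref{correct}, applied to Example~\ref{koszul}, gives
$\psi\in H^p(D,\Lambda^{k+1}\C^m)$ with $\iota\psi=\phi$. Thus the Koszul
complex is exact. Applying this to translates of an arbitrary bounded $F$, we
see that the Taylor spectrum is contained in the closure of $F(D)$.
Conversely, for $z\in D$ every function in the image of the last map in the
Koszul complex of $F-F(z)$ vanishes at $z$. Hence the spectrum contains
$F(D)$, and it is closed.
\end{proof}

\begin{remark}
We have not tried to optimize the exponent $r+4$. In strictly pseudoconvex
domains sharper estimates are given in \cite{AC2} and \cite{A3}.
\end{remark}

\begin{remark}
The argument is specific to two variables. There the chain ends with $v_3$,
and the test objects for $\dbar_b$ are functions, so that their Poisson
integrals are holomorphic when they are CR. We make no claim about domains
of finite type in higher dimensions.
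\end{remark}

\end{document}
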